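\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\me}{\mathrm{e}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\sgn}{sign}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\title{On slow passage through dense resonances\\ and the lifetime of adiabatic invariants\\ in multi-frequency Hamiltonian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study an analytic Hamiltonian system with $n\ge2$ fast phases. It is a perturbation of size $\mu$ of a quasi-convex integrable system, and its parameters vary at a rate $\eps\ll\mu$, so that a phase point crosses a dense set of resonances. We prove an asymptotic formula for the total effect of these resonances. For most initial data the actions change by $\sqrt\mu$ times an explicit sum of separatrix areas, which depends neither on the phases nor on $\eps$. The formula is valid down to $\eps=\exp(-\mu^{-a})$, $a<1/(2n-2)$. For a periodic variation of the frequency ratios and a generic perturbation, we deduce that all solutions outside a set of arbitrarily small measure lose adiabatic invariance within $\sim\mu^{-1/2}$ periods. This time is sharp. For $n=2$ this holds in the whole range of $\eps$. For $n\ge3$ it holds when $\eps/\mu$ is a small constant, and the lifetime is then of order $\eps^{-3/2}$.
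\end{abstract}

\section{Introduction}

A nearly integrable system with slowly varying parameters is described by a Hamiltonian
\begin{equation}\label{Ham}
H(I,\ph,\tau)=H_0(I,\tau)+\mu H_1(I,\ph,\tau),\qquad \tau=\eps t .
\end{equation}
The variables $I\in\R^n$, $\ph\in\T^n=\R^n/2\pi\Z^n$ are action-angle variables of $H_0$. The small parameter $\mu$ measures non-integrability, and the small parameter $\eps$ is the rate of variation. With $\omega=\partial_IH_0$, the motion obeys
\begin{equation}\label{motion}
\dot I=-\mu\,\partial_\ph H_1,\qquad \dot\ph=\omega(I,\tau)+\mu\,\partial_IH_1 .
\end{equation}

For $n=1$ and $\omega\ne0$ the action is an adiabatic invariant. If the system is nonlinear and periodic in $\tau$, the action stays near its initial value forever, by a theorem of Arnold \cite{Arn}. For $n\ge2$ the ratios of the frequencies in general vary with $\tau$, and resonances $k\cdot\omega=0$, $k\in\Z^n\setminus\{0\}$, occur at a dense set of times. The question of what then happens to the actions goes back to Dirac \cite{Dir}.

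Most known results concern the case $\eps\sim\mu$. One resonance then produces a jump of the actions of order $\sqrt\eps$, which depends on the phase at the crossing \cite{Chi,KC}. For quasi-linear systems Neishtadt and Su \cite{NS} computed it with an error $O(\eps^{3/2})$. For all resonances together there is an upper bound: during time $1/\eps$ the actions change by $O(\sqrt\eps)$ on average over initial data. This is due to Neishtadt \cite{N76}, with a method originating in \cite{Kas}; see also \cite{LM}. So the actions of most solutions survive for times $o(\eps^{-3/2})$. Repeated crossings are expected to destroy them afterwards. The usual argument treats the phases at different crossings as independent random variables \cite{NV,ANVM}. Dolgopyat \cite{Dol} justified this for one fast phase and isolated resonances, under non-degeneracy conditions. We know of no published result of this kind for dense resonances.

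For $\eps\ll\mu$ the effect of one isolated resonance is also known. A point that is not captured is shifted by an amount proportional to the area enclosed by the separatrices. This is the phase displacement of accelerator physics \cite{SS}, and it follows from the theory of separatrix crossing with one degree of freedom \cite{N75,CET}. That theory does not apply directly to (\ref{Ham}). The system with frozen $\tau$ is not integrable, and the smaller $\eps$ is, the more resonances have time to act. If $H_0$ does not depend on $\tau$, the resonances do not move and Nekhoroshev-type estimates hold \cite{GZ,Bou,FW}.

Below we prove that for $\eps\ll\mu$ the phase displacements from all resonances simply add up. This holds for any number of frequencies and for rates $\eps$ as small as an exponential of a negative power of $\mu$. The sum does not depend on the phases, so the formula can be iterated without any statement about their independence. In this way we show that for generic multi-frequency systems the conclusion of Arnold's theorem fails for nearly all solutions, and we find the time at which it fails. The last section contains an explicit example.

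\section{Main theorems}

Let $B\subset\R^n$, $n\ge2$, be an open ball, and let $H_0$, $H_1$ be real analytic near $\bar B\times\T^n\times[0,1]$. Fix $\sigma>0$ such that the Fourier coefficients $H_{1,l}(I,\tau)$ of $H_1$ are $O(\me^{-3\sigma|l|})$ in a complex neighbourhood of $\bar B\times[0,1]$. All norms of vectors are Euclidean. We assume that $H_0$ is quasi-convex: $\omega\ne0$, and the Hessian is positive definite on $\omega^\perp$. Thus, for some $C_0$,
\begin{equation}\label{qc}
\xi\cdot\partial_I^2H_0\,\xi+C_0(\partial_IH_0\cdot\xi)^2\ge|\xi|^2/C_0,\qquad \xi\in\R^n .
\end{equation}

From now on $k$ runs over primitive integer vectors, one from each pair $\pm k$. Let $\Sigma_k\subset\bar B\times[0,1]$ be the resonant surface $k\cdot\omega=0$. At a point of $\Sigma_k$ put
\[
g_k=k\cdot\partial^2_IH_0\,k>0,\qquad F_k(\theta)=\sum_{j\ne0}H_{1,jk}\,\me^{ij\theta},\qquad F_k^*=\max_\theta F_k(\theta).
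\]
The outer separatrices of the pendulum $\frac12g_kP^2+F_k(\theta)$ enclose the area
\[
S_k=2\int_0^{2\pi}\sqrt{2\big(F_k^*-F_k(\theta)\big)/g_k}\;\dif\theta .
\]
Define the vector field
\begin{equation}\label{v}
v(I)=\frac1{2\pi}\sum_k\ \sum_{\tau_*\in[0,1]:\ k\cdot\omega(I,\tau_*)=0}\sgn\big(k\cdot\partial_\tau\omega(I,\tau_*)\big)\,S_k(I,\tau_*)\,k .
\end{equation}
The series converges in $L^1(B)$, see Section \ref{zones}.

Fix a smaller concentric ball $B_0$. Solutions are regarded as functions of $\tau$, with initial data $x=(I(0),\ph(0))$ in $\cX=B_0\times\T^n$. We write $\mes$ for Lebesgue measure and put
\[
\nu=\eps/\mu,\qquad \Theta=1\ \text{ if } n=2,\qquad \Theta=1/\nu\ \text{ if } n\ge3 .
\]

\begin{thm}\label{thm1}
Let $0<a<1/(2n-2)$. There is $\kappa>0$, and for every $\eta>0$ there are $\nu_0,\mu_0,C_\eta>0$, with the following property. If $\mu\le\mu_0$ and
\begin{equation}\label{range}
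\exp(-\mu^{-a})\le\eps\le\nu_0\mu ,
\end{equation}
then there is a set $\cE\subset\cX$ outside which the solutions are defined for $0\le\tau\le1$, and
\begin{gather}
\int_{\cX\setminus\cE}\big|I(1)-I(0)-\sqrt\mu\,v(I(0))\big|\,\dif x\le\eta\sqrt\mu ,\label{formula}\\
\mes\cE\le C_\eta\min(\mu^\kappa,\ \Theta\sqrt\mu).\label{mesE}
\end{gather}
\end{thm}

In particular, $(I(1)-I(0))/\sqrt\mu\to v(I(0))$ in measure as $\mu\to0$ and $\nu\to0$ in the range (\ref{range}), for every $n$. In the remaining statements $H_0$ and $H_1$ are analytic and $1$-periodic in $\tau$.

\begin{thm}\label{thm2}
Let $v\neq0$ almost everywhere in $B_0$. For any $T>0$ and $\eta>0$ there are $\nu_0,d>0$ such that the following is true for all sufficiently small $\mu$, in each of the cases
\begin{itemize}
\item[(a)] $n=2$, and $\eps$ satisfies (\ref{range}) with a fixed $a<1/2$;
\item[(b)] $n\ge3$, and $\eps=\nu\mu$ with a fixed $\nu\in(0,\nu_0]$.
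\end{itemize}
For all $x\in\cX$ outside a set of measure at most $\eta$,
\begin{equation}\label{destr}
|I(\tau)-I(0)|\ge d/\Theta\quad\text{for some }\tau\in[0,T/\sqrt\mu\,].
\end{equation}
On the other hand, for small $\varrho>0$ and any integer $N\ge1$, the set of $x$ for which $|I(\tau)-I(0)|$ reaches $\varrho$ on $[0,N]$ has measure at most $CN\sqrt\mu/\varrho$.
\end{thm}

In both cases $d/\Theta$ does not depend on $\mu$. Hence the lifetime of the adiabatic invariants is of order exactly $\mu^{-1/2}$ periods. In case (b) this is $t\sim\eps^{-3/2}$.

\begin{thm}\label{thm3}
Suppose that $\omega/|\omega|$ is not independent of $\tau$. Consider the Banach space of real functions $H_1$ that are bounded and holomorphic in a given complex neighbourhood, of uniform width, of $\bar B\times\T^n\times\R/\Z$. For $H_1$ in a dense $G_\delta$ subset of this space, $v\ne0$ almost everywhere.
\end{thm}

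The following points go beyond the work quoted in the Introduction:
\begin{itemize}
\item (\ref{formula}) is an asymptotic formula for the joint effect of all resonances, and it requires no non-degeneracy of the potentials $F_k$;
\item it holds for exponentially small rates, up to the exponent $1/(2n-2)$ familiar from Nekhoroshev theory for autonomous systems \cite{BM};
\item the destruction of adiabatic invariance is proved for nearly all initial data, with no assumption of random phases.
\end{itemize}

Iteration of Theorem \ref{thm1} also describes how the actions move.

\begin{cor}\label{cor1}
Under the conditions of Theorem \ref{thm1}, let $N\le T/\sqrt\mu$. For a given solution consider the periods $[m,m+1]$, $0\le m<N$, such that $I(\tau)\in B_0$ for $\tau\le m$. Call such a period exceptional if $(I(m),\ph(m))\in\cE$. Then the number of exceptional periods has integral at most $C_\eta T\Theta$ over $\cX$, and
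\[
\int_\cX\ \sum_{m\ \text{\rm not exceptional}}\big|I(m+1)-I(m)-\sqrt\mu\,v(I(m))\big|\,\dif x\le\eta T .
\]
\end{cor}

So in cases (a) and (b) the actions drift with velocity $\sqrt\mu\,v(I)$ per period, and the drift is interrupted on average a bounded number of times. We do not determine the statistics of these interruptions. For $n\ge3$ we do not prove that (\ref{destr}) holds with $d$ in place of $d/\Theta$. The loss comes from double resonances, which a captured solution has to cross.

{\bf Remark.} A $\tau$-dependent passage to action-angle variables adds an analytic term $\eps H_2$ to (\ref{Ham}). Theorems \ref{thm1} and \ref{thm2} remain valid with the same $v$. Indeed, the constants in Theorem \ref{thm1} depend on $H_1$ only through the bound on its Fourier coefficients, and replacing $H_1$ by $H_1+\nu H_2$ changes $v$ by $O(\sqrt\nu)$ in $L^1$, see (\ref{cont}).

\section{Procedure of perturbation theory}

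We denote by $C,c$ positive constants that do not depend on $\mu,\eps,k$. Dependence on further data is shown by subscripts. We may assume that $C_0$ in (\ref{qc}) also bounds the first and second derivatives of $H_0$ in a complex neighbourhood. A real analytic function $h(I,\tau)$ is called \emph{regular} on a complex domain if its first and second derivatives are bounded there by $2C_0$ and, at real points, it satisfies (\ref{qc}) with $2C_0$ in place of $C_0$.

\subsection{Normal form with slow time}

The first lemma is a version of the normal form lemmas of Neishtadt \cite{N84} and P\"oschel \cite{Pos}. Let $D$ be a set of real points $(I,\tau)$ and $D_r$ its complex $r$-neighbourhood, $r\le1$. For $f=\sum f_l(I,\tau)\me^{il\cdot\ph}$ and $0<\rho\le1$ put
\[
\|f\|_\rho=\sum_l\me^{\rho\sigma|l|}\sup_{D_{\rho r}}|f_l| .
\]
For a subspace $\Lambda\subset\R^n$ let $\Pi f$ be the sum of the harmonics with $l\in\Lambda$.

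\begin{lem}\label{NF}
Let $h(I,\tau)$ and $f$ be real analytic over $D_r$, with $\|f\|_1\le\lambda$ and $\eps\le\lambda$. Suppose that, for an integer $K\ge1$,
\[
|l\cdot\partial_Ih|\ge\alpha\ \text{ on }D_r\ \text{ for all } l\in\Z^n\setminus\Lambda,\ |l|\le K,\qquad K\lambda\le c_0\alpha r ,
\]
where $c_0=c_0(n,\sigma)$ is small. Then there is a $\tau$-dependent canonical transformation, defined together with its inverse for real $(I,\tau)\in D_{r/2}$, which shifts $I$ by $O(\lambda/\alpha)$ and $\ph$ by $O(\lambda/(\alpha r))$, and takes the Hamiltonian $h+f$ to $h+Z+R$ with
\[
Z=\Pi Z,\qquad \|Z-\Pi f\|_{1/4}\le \frac{C\lambda^2}{\alpha r},\qquad \|R\|_{1/4}\le C\lambda\me^{-cK}.
\]
\end{lem}

\begin{proof}
Add to the Hamiltonian the term $\eps\mathcal T$, with $\mathcal T$ conjugate to $\tau$. Let $f^\flat$ be the sum of the harmonics of $f$ with $l\notin\Lambda$, $|l|\le K$, and let $f^\sharp=f-f^\flat$. Put $d_j=(K^{-1}+2^{-j/4})/40$, $\rho_0=1$, $\rho_{j+1}=\rho_j-2d_j$. Then $\rho_K>0.6$.

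Start with $f_0=f$. Suppose that after $j$ steps the Hamiltonian is $h+\eps\mathcal T+Z_j+f_j$, where $Z_j=\sum_{i<j}f_i^\sharp$ and $\|f_i\|_{\rho_i}\le2^{-i}\lambda$ for $i\le j$. Solve $\{h,Y_j\}=-f_j^\flat$ with $\|Y_j\|_{\rho_j}\le\|f_j\|_{\rho_j}/\alpha$, and put $\cL=\{\cdot,Y_j\}$. The time-one map of $Y_j$ gives a Hamiltonian of the same form, with
\[
f_{j+1}=\sum_{m\ge1}\frac{\cL^m(\eps\mathcal T+Z_j+f_j)}{m!}-\sum_{m\ge1}\frac{\cL^mf_j^\flat}{(m+1)!}.
\]
Cauchy estimates give $\|\{u,w\}\|_\rho\le C\|u\|_{\rho+d}\|w\|_{\rho+d'}/(rdd')$ and $\|\partial_\tau u\|_\rho\le\|u\|_{\rho+d}/(rd)$. Applying the first of them $m$ times with $d=d_j/m$, $d'=d_j$, we get
\[
\frac1{m!}\|\cL^mu\|_{\rho_{j+1}}\le\Big(\frac{C\|Y_j\|_{\rho_j}}{rd_j^2}\Big)^m\|u\|_{\rho_j-d_j}\le(Cc_0)^m\|u\|_{\rho_j-d_j}.
\]
Each $f_i$, $i\le j$, is controlled with a margin at least $d_i$ beyond $\rho_j-d_j$. Therefore
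\[
\|f_{j+1}\|_{\rho_{j+1}}\le\frac{C\|f_j\|_{\rho_j}}{\alpha rd_j}\Big(\eps+\sum_{i\le j}\frac{2^{-i}\lambda}{d_i}\Big)\le\frac{C\lambda}{\alpha rd_j}\|f_j\|_{\rho_j}\le\frac12\|f_j\|_{\rho_j}.
\]
Since $d_0\ge1/40$, we also have $\sum_{i\ge1}\|f_i\|_{\rho_i}\le C\lambda^2/(\alpha r)$. After $K$ steps put $Z=\Pi Z_K$ and $R=Z_K-Z+f_K$. The function $Z_K-Z$ contains only harmonics with $|l|>K$, which gives the bound for $R$. The bounds for the shifts follow from $\sum_j\|Y_j\|_{0.6}\le2\lambda/\alpha$.
\end{proof}

The next lemma bounds the speed of the actions in slow time. It uses the confinement by energy known from Nekhoroshev theory \cite{Nek,Pos}. Put $p=n^2+4n+1$.

\begin{lem}\label{speed}
Let $h$ be regular in the complex $r_0$-neighbourhood of a real point $(I^0,\tau^0)$, and let $\|f\|_1\le\lambda$ there. Let $r_0$ be small enough, let $N$ be a large enough integer, and suppose that
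\[
\sqrt\lambda\,N^p\le r_0,\qquad \me^{-\sqrt N}\le\eps\le\lambda .
\]
Then there is $r\in[\sqrt\lambda,\sqrt\lambda N^p]$ such that every solution for $h+f$ with $I(\tau^0)=I^0$ satisfies $|I(\tau)-I^0|\le Cr$ for $0\le\tau-\tau^0\le r$. Consequently, as long as the assumptions hold at the points of a solution,
\[
|I(\tau)-I(\tau^0)|\le C(\tau-\tau^0+\sqrt\lambda\,N^p).
\]
\end{lem}

\begin{proof}
Put $\omega^0=\partial_Ih(I^0,\tau^0)$ and $\alpha_j=\sqrt\lambda N^{(n+3)j}$. Let $\Lambda_j$ be spanned by the integer vectors $l$ with $|l|\le N$, $|l\cdot\omega^0|\le\alpha_j$. These spaces increase, so $\Lambda_j=\Lambda_{j+1}=:\Lambda$ for some $j\le n$. A basis of $\Lambda$ formed by such vectors has Gram determinant at least $1$, so the vectors of the dual basis have length at most $N^{n-1}$. Hence the projection of $\omega^0$ onto $\Lambda$ has length at most $r:=N^n\alpha_j$.

Apply Lemma \ref{NF} in the $Nr$-neighbourhood of $(I^0,\tau^0)$, with $K=N$ and $\alpha=\alpha_{j+1}/2=N^3r/2$. The new action $I'$ satisfies $|I'-I|\le r$. Put $\xi=I'(\tau)-I'(\tau^0)$, and follow the solution while $\tau-\tau^0\le r$ and $|\xi|\le Nr/16$. Only $R$ changes the component of $\xi$ orthogonal to $\Lambda$, so this component is at most $C\lambda\me^{-cN}/\eps\le\lambda$. Thus $|\partial_Ih\cdot\xi|\le C(r+\varrho)|\xi|+C\lambda$ at real points within distance $\varrho\le r_0$ of $(I^0,\tau^0)$. Since $r_0$ is small, Taylor's formula and (\ref{qc}) give
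\[
\mathcal V:=h(I',\tau)-h(I'(\tau^0),\tau)+Z+R\ \ge\ c|\xi|^2-Cr|\xi|-C\lambda .
\]
The derivative of $\mathcal V$ along the solution equals its partial derivative in $\tau$, which is $O(|\xi|+\lambda/r)$. Also $\mathcal V(\tau^0)=O(\lambda)$. For $\Xi=\max|\xi|$ we obtain $\Xi^2\le C(r\Xi+\lambda)$. Hence $\Xi\le Cr<Nr/16$.
\end{proof}

\subsection{Resonant zones}\label{zones}

\begin{lem}\label{measure}
For fixed $\tau$ and linearly independent $l,l'\in\R^n$,
\[
\mes\{I\in B:|l\cdot\omega|\le\alpha\}\le \frac{C\alpha}{|l|},\qquad
\mes\{I\in B:|l\cdot\omega|\le\alpha,\ |l'\cdot\omega|\le\alpha'\}\le\frac{C\alpha\alpha'}{|l\wedge l'|}.
\]
For a regular $h$ in a ball of radius $\varrho\le1$, the first estimate holds for $l\cdot\partial_Ih$ with the additional factor $\varrho^{n-1}$.
\end{lem}

\begin{proof}
Consider $l\cdot\omega/|l|$ on a segment parallel to $l$. By (\ref{qc}) its derivative is at least $c$ wherever its absolute value is at most $c$. So for $\alpha\le c|l|$ the first set meets the segment in an interval of length $O(\alpha/|l|)$. For larger $\alpha$ the first estimate is trivial. The same argument applies to $h$.

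On the second set, the projection $\omega'$ of $\omega$ onto the plane spanned by $l,l'$ has length at most $(\alpha|l'|+\alpha'|l|)/|l\wedge l'|$. If this number exceeds $c$, the second estimate follows from the first one, applied to $l$ or to $l'$. Otherwise restrict the map $I\mapsto\omega'$ to a parallel affine plane. By (\ref{qc}) its derivative is uniformly positive definite within a fixed distance of the set, so on the set it has bounded multiplicity and Jacobian at least $c$. The image lies in a parallelogram of area $4\alpha\alpha'/|l\wedge l'|$.
\end{proof}

The same monotonicity shows that $\Sigma_k$ is a graph in the direction $k$, with slope bounded uniformly in $k$. Its area is therefore bounded, and so is the integral over $I$ of the number of zeros of $k\cdot\omega(I,\cdot)$. By Sard's theorem, for almost every $I$ these zeros are simple and differ from $0$ and $1$, for all $k$. We call such $I$ \emph{typical}. Since $|S_kk|\le C\me^{-\sigma|k|}$, the series (\ref{v}) converges in $L^1$. By the inequality $|\sqrt s-\sqrt{s'}|\le\sqrt{|s-s'|}$, two perturbations $H_1$, $H_1'$ give fields with
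\begin{equation}\label{cont}
\|v-v'\|_{L^1}\le C\sup|H_1-H_1'|^{1/2},
\end{equation}
the supremum being taken over the complex neighbourhood.

Fix $\kappa>0$ with $(n-1)a+(n+30)\kappa<1/2$, and put
\[
\delta_j=\mu^{1/2-j\kappa},\qquad L=\lceil\ln^2\mu\rceil,\qquad K=\lceil\mu^{-a-\kappa}\rceil,\qquad
\alpha=\begin{cases}L^{-2},&n=2,\\ K\delta_5,&n\ge3.\end{cases}
\]
We assume that $\mu$ is small and $\exp(-\mu^{-a})\le\eps\le\mu$. In both cases $\alpha\ge K\delta_5$.

Take a concentric ball $B_1$ with $B_0\Subset B_1\Subset B$. A solution is \emph{stopped} when $I$ reaches $\partial B_1$, and is not considered afterwards. A point $(I,\tau)\in\bar B_1\times[0,1]$ is
\begin{itemize}
\item of \emph{type} $0$ if $|k\cdot\omega|\ge\delta_3$ for all $|k|\le L$;
\item of \emph{type} $k$, where $|k|\le L$, if $|k\cdot\omega|<\delta_3$ and $|l\cdot\omega|\ge2\alpha$ for all $l\in\Z^n\setminus\Z k$ with $|l|\le K$;
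\item \emph{bad} otherwise.
\end{itemize}
These cases exclude each other. Divide $[0,1]$ into equal intervals of length between $\delta_1/2$ and $\delta_1$. Along a given solution, each interval receives the type of the point $(I,\tau)$ at its left end. Let $N_b$ be the number of bad intervals.

We shall constantly use Liouville's theorem in the following form. The integral over initial data of a non-negative function, evaluated on the solution at a fixed time, is at most the integral of this function over the phase space. This remains true in any canonical variables.

\begin{lem}\label{bad}
We have $\int_\cX N_b\,\dif x\le\mu^{2\kappa}$, and $N_b=0$ if $n=2$. If $\eps\ge\mu^{3/2}$, then $I$ varies by $O(\delta_1)$ on each bad interval.
\end{lem}

\begin{proof}
For $n=2$ and $l\notin\Z k$ we have $|\omega|\le|k\cdot\omega||l|+|l\cdot\omega||k|$. So $|k\cdot\omega|<\delta_3$ implies $|l\cdot\omega|\ge c/L$ for $|l|\le K$, and there are no bad points.

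Let $n\ge3$. On the set $|k\cdot\omega|<\delta_3$, two vectors of length at most $K$ that are congruent modulo $\Z k$ give values of $l\cdot\omega$ differing by at most $\alpha$. Hence it suffices to take one $l$ from each class and to replace $2\alpha$ by $3\alpha$. The projections of the classes onto $k^\perp$ are $1/|k|$-separated, so the sum of $1/|k\wedge l|$ over these representatives is $O((|k|K)^{n-2})$. By Lemma \ref{measure},
\[
\int_\cX N_b\,\dif x\le C\delta_1^{-1}L^{2n}\delta_3\,\alpha K^{n-2}\le CL^{2n}\mu^{1/2-(n-1)a-(n+6)\kappa}\le\mu^{2\kappa}.
\]
The last claim is Lemma \ref{speed} with $h=H_0$, $\lambda=C\mu$, $N=4L$, $r_0=\delta_1$.
\end{proof}

\subsection{Motion far from resonances of low order}

Apply Lemma \ref{NF} to the set $D$ of all points of type $0$, with $\Lambda=\{0\}$, radius $\delta_2$, order $L$, and lower bound $\delta_3/2$ for the divisors. We get a new action $J_0$ with
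\begin{equation}\label{J0}
|J_0-I|\le C\mu^{1/2+3\kappa}.
\end{equation}
The new Hamiltonian is $h+R$, where $h=H_0+Z$ does not depend on the phases. It is regular on $D_{\delta_2/8}$, because $Z=O(\mu)=o(\delta_2^2)$. The remainder $R$ is smaller than any power of $\mu$, but it may be much larger than $\eps$. We therefore treat it as a new perturbation, as is done in proofs of superexponential stability \cite{MG}.

\begin{lem}\label{far}
On an interval of type $0$ the action $I$ varies by $O(\delta_1)$. The sum of the oscillations of $J_0$ over all intervals of type $0$ has integral $O(\mu^3)$ over $\cX$.
\end{lem}

\begin{proof}
Put $N=\lceil1/\mu\rceil$, $\vartheta=N^{-n-7}$, $\lambda=\vartheta^2N^{-2p}$. Then $\|R\|_{1/4}\le\lambda\mu^3$. If $\eps\ge\lambda$, then $\dif J_0/\dif\tau=O(\mu^3)$ and we are done.

Let $\eps<\lambda$. Note that $\eps\ge\me^{-\sqrt N}$. We use the previous lemmas for $h+R$, with $\sigma/4$ in place of $\sigma$. By Lemma \ref{speed}, $J_0$ varies by $O(\Delta\tau+\vartheta)$ in slow time $\Delta\tau$. So the solution stays in $D_{\delta_2/32}$, and the first claim follows.

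Subdivide the interval into steps of length between $\vartheta/2$ and $\vartheta$. Suppose that at the start of a step $|l\cdot\partial_Ih|\ge N^3\vartheta$ for all $0<|l|\le N$. Apply Lemma \ref{NF} in the $N\vartheta$-neighbourhood of this point, with $\Lambda=\{0\}$ and order $N$. It shows that on this step $J_0$ changes by
\[
O\big(\lambda/(N^3\vartheta)+\vartheta\lambda\me^{-cN}/\eps\big)=O(N^{-3}\vartheta).
\]
On any other step it changes by $O(\vartheta)$. Cover the possible values of $J_0$ by $O(\delta_2^{-n})$ balls of radius $\delta_2/32$. By Lemma \ref{measure}, a given step is of the second kind for initial data of measure $O(N^{n+3}\vartheta/\delta_2)=O(N^{-3})$. Sum over all steps, and add $O(\vartheta)$ per interval for the motion inside a step. The total is $O(N^{-3}+\vartheta/\delta_1)=O(\mu^3)$.
\end{proof}

\subsection{Motion near a resonance}\label{near}

Apply Lemma \ref{NF} to the set of all points of type $k$, with $\Lambda=\R k$, radius $\delta_4$, order $K$, and lower bound $\alpha$. This gives one transformation for all intervals of type $k$. Denote the new variables by $I',\ph'$, and put $\theta=k\cdot\ph'$. Then $|I'-I|\le C\mu^{1/2+5\kappa}$, $|\ph'-\ph|\le C\mu^{9\kappa}$, and the Hamiltonian becomes
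\[
H_0(I',\tau)+\mu G(I',\theta,\tau)+R .
\]
Here $R/\eps$ and its derivatives are $O(\mu^\infty)$, that is, smaller than any power of $\mu$. The difference $G-H_{1,0}-F_k$ is $O(\mu^{9\kappa})$. Its derivatives in $I'$ and $\tau$ are $O(\gamma)$, where
\begin{equation}\label{gamma}
\gamma=\frac{\mu}{\alpha\delta_4^2}\le\mu^{-1/2+13\kappa},\qquad\text{and}\quad\gamma\le1\ \text{ if }n=2 .
\end{equation}

Follow a solution on an interval of type $k$ while $I'$ stays within $\delta_3$ of its starting value. Lemma \ref{crude} will show that this covers the whole interval. Let $I_*=I_*(I',\tau)$ be the point of the line $I'+\R k$ at which $k\cdot\omega=0$. It has derivatives bounded uniformly in $k$, and
\[
\partial_\tau I_*=\beta k,\qquad \beta=-k\cdot\partial_\tau\omega/g .
\]
Here and below $g=g_k$, $\beta$, $F=F_k$ and $F^*=F_k^*$ are evaluated at $(I_*,\tau)$. Define $z$ by
\[
I'=I_*+\sqrt\mu\,z\,\hat k,\qquad \hat k=\sqrt{2/g}\;k .
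\]
Then $c\le|\hat k|\le C$ and $|z|\le C\mu^{-3\kappa}$. Introduce the energy
\[
E=\mu^{-1}\big(H_0(I',\tau)-H_0(I_*,\tau)\big)+G(I',\theta,\tau)-H_{1,0}(I_*,\tau).
\]
By Taylor's formula,
\begin{equation}\label{E}
E=z^2+F(\theta)+Q,\qquad |Q|\le C\sqrt\mu\,(1+|z|^3)+C\mu^{9\kappa}\le C\mu^{9\kappa}.
\end{equation}

For frozen $\tau$, both $I_*$ and $E$ are exact first integrals of $H_0+\mu G$. So, up to $O(\mu^\infty)$, their derivatives along the solution equal their partial derivatives in $\tau$. This is why no factor $1/\eps$ appears in them. Using $\omega(I_*,\tau)\cdot\partial_\tau I_*=0$, we find
\begin{equation}\label{eqs}
\begin{split}
\frac{\dif I_*}{\dif\tau}&=\beta k+O(\mu^\infty),\\
\frac{\dif E}{\dif\tau}&=-\beta\sqrt{2g/\mu}\;z+O(1+z^2+\gamma),\\
\nu\frac{\dif\theta}{\dif\tau}&=\sqrt{2g/\mu}\;z+|k|\,O(1+z^2+\gamma).
\end{split}
\end{equation}
Note that $\sqrt\mu\,(1+z^2+\gamma)=O(\mu^{13\kappa})$ and $\sqrt{2g}\,\hat k=2k$. We put $u=E-F^*$. The separatrix corresponds to $u=0$.

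\section{Proofs of the theorems}

We first construct modified actions near a resonance and estimate the measure of captured solutions. Then we add up the increments over all intervals, which gives Theorem \ref{thm1}. The statements on periodic systems are deduced from it.

\subsection{Principal lemmas}

The modified actions are Lipschitz along solutions, and their derivatives are understood almost everywhere. The first of them gives a bound that can be summed over $k$. Put $m=m_k=C\me^{-2\sigma|k|}+\mu^\kappa$, with $C$ such that $|F+Q|\le m$. Define
\[
J_k=I_*+\sqrt\mu\,\sgn(z)\,\psi(E)\,\hat k,\qquad
\psi(E)=\begin{cases}\sqrt E-m/\sqrt E,&E\ge m,\\0,&E<m.\end{cases}
\]
This function is continuous, because $E\le m$ at $z=0$.

\begin{lem}\label{crude}
On an interval of type $k$ the action $I$ varies by $O(\delta_1)$, and
\[
|J_k-I|\le\frac{C\sqrt\mu}{1+|z|},\qquad \Big|\frac{\dif J_k}{\dif\tau}\Big|\le\frac{Cm}{m+z^2}+C\mu^{12\kappa}.
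\]
The total variation of $J_k$ over all intervals of type $k$ has integral at most $C\sqrt{\mu m_k}$ over $\cX$.
\end{lem}

\begin{proof}
If $E<m$, then $z^2\le2m$. If $E\ge m$, then $E\ge(m+z^2)/3$ and $\big||z|/\sqrt E-1\big|\le m/E$. In both cases
\[
\big|\psi(E)-|z|\big|\le\frac{Cm}{\sqrt{m+z^2}},\qquad \big|1-2|z|\psi'(E)\big|\le\frac{Cm}{m+z^2}.
\]
Since $\psi'\le\mu^{-\kappa/2}$, equations (\ref{eqs}) give
\[
\frac{\dif J_k}{\dif\tau}=\beta k\big(1-2|z|\psi'(E)\big)+O(\mu^{12\kappa}).
\]
This proves both inequalities. They show that $I'$ moves by $O(\delta_1)=o(\delta_3)$, so they hold on the whole interval. Finally, integrate the second inequality along lines parallel to $k$, over $|z|\le C\mu^{-3\kappa}$. The result is $O(\sqrt\mu(\sqrt m+\mu^{9\kappa}))$, and Liouville's theorem completes the proof.
\end{proof}

The second modified action gives the exact contribution of a fixed resonance. Fix $k$ and $b\in(0,1)$, and let $\mu$ be small depending on them. Take a smooth non-decreasing function $\chi$ with $\chi(u)=0$ for $u\le b$ and $\chi(u)=1$ for $u\ge2b$. For $u\ge0$ put
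\[
y(u,\theta)=\sqrt{u+F^*-F(\theta)},\qquad A(u)=\frac1{2\pi}\int_0^{2\pi}y\,\dif\theta ,
\]
\[
\Psi(u)=\int_0^u\chi A'\,\dif u,\qquad U(u,\theta)=\chi(u)\int_0^\theta\Big(\frac1{2y}-A'(u)\Big)\dif\theta .
\]
Extend $\Psi$ and $U$ by zero to $u<0$. The function $U$ is $2\pi$-periodic in $\theta$. Define
\[
\tilde J_k=I_*+\sqrt\mu\,\sgn(z)\big(\Psi(u)-\nu\beta U(u,\theta)\big)\hat k,\qquad
W_k=\hat k\int_b^{2b}\chi'A\,\dif u .
\]
The vector $W_k$ is a Lipschitz function on $\Sigma_k$ which does not depend on $\mu$ or $\eps$. Since $0\le A(u)-A(0)\le\sqrt u$ and $2A(0)\hat k=S_kk/(2\pi)$, we have
\begin{equation}\label{W}
\big|2W_k-S_kk/(2\pi)\big|\le C\sqrt b .
\end{equation}

\begin{lem}\label{fine}
On intervals of type $k$,
\begin{align}
I-\tilde J_k&=\sqrt\mu\,\sgn(z)W_k+O_{k,b}\Big(\frac{\sqrt\mu}{1+|z|}\Big),\label{offset}\\
\frac{\dif\tilde J_k}{\dif\tau}&=\beta k\big(1-\chi(u)\big)+O_{k,b}\Big(\mu^{9\kappa}+\frac\nu{1+z^2}\Big).\label{dJ}
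\end{align}
The total variation of $\tilde J_k$ over those times in these intervals at which $u>-b$ has integral at most $\sqrt\mu\,\big(C\sqrt b+C_{k,b}(\nu+\mu^{6\kappa})\big)$ over $\cX$.
\end{lem}

\begin{proof}
For large $u$ we have $U=O(u^{-3/2})$ and $\partial_uU=O(u^{-5/2})$. Integration by parts gives $\Psi\hat k=A\hat k-W_k$ for $u\ge2b$. Also $A(u)=|z|+O(1/|z|)$ for large $|z|$, by (\ref{E}). This proves (\ref{offset}) for large $|z|$. For bounded $z$ it is trivial.

Near $z=0$ we have $u<b$, so $\sgn(z)$ causes no discontinuity. At fixed $u,\theta$, the functions $\Psi$ and $U$ are Lipschitz in $(I_*,\tau)$ with constant $C_{k,b}$, and so is $F^*$. From (\ref{eqs}) we get
\[
\frac{\dif\tilde J_k}{\dif\tau}=\beta k\Big(1-2|z|\chi A'-2|z|\chi\Big(\frac1{2y}-A'\Big)\Big)+O_{k,b}\big(\mu^{13\kappa}+\nu|z||\partial_uU|\big).
\]
The terms with $A'$ cancel. Where $\chi\ne0$ we have $y^2=z^2+Q\ge b$, so $|z|/y=1+O_b(\mu^{9\kappa})$. This gives (\ref{dJ}).

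For $u>-b$ the first term in (\ref{dJ}) is bounded and is supported where $|z^2+F-F^*|\le3b$. For fixed $I_*$ and $\theta$, such $z$ form a set of length $O(\sqrt b)$. Now integrate as in Lemma \ref{crude}.
\end{proof}

Call a solution \emph{$(k,b)$-captured} if $u\le-b$ at some time in an interval of type $k$. Such a solution cannot leave the potential well quickly, and for this reason such solutions are rare.

\begin{lem}\label{well}
Let $I_*(\tau)$, $\theta(\tau)$, $u(\tau)$ be Lipschitz functions with $(I_*,\tau)\in\Sigma_k$, and let $\cQ(\tau)\ge1$. Suppose that, while $u\le0$,
\[
u\ge F(\theta)-F^*-\frac b8,\qquad
\Big|\frac{\dif I_*}{\dif\tau}\Big|+\Big|\frac{\dif u}{\dif\tau}+\nu\beta\frac{\dif\theta}{\dif\tau}\Big|\le C_k\cQ .
\]
There is $c_1=c_1(k,b)\in(0,1/2)$ such that, if $\nu\le c_1$ and $u(\tau^0)\le-b/2$, then $u(\tau)<-b/4$ as long as $\big|\int_{\tau^0}^\tau\cQ\,\dif\tau\big|\le c_1$.
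\end{lem}

\begin{proof}
Follow the functions until $u$ first equals $-b/4$. The total variation of $(I_*,\tau)$ is $O_k(c_1)$. Let $\theta^*$ be a maximum point of $F$ at time $\tau^0$. If $\theta=\theta^*$ modulo $2\pi$, then $u\ge-b/8-C_kc_1>-b/4$. Hence $\theta$ stays in an interval of length $2\pi$. Integration by parts gives $\int\beta\,\dif\theta=O_k(1)$. So $u$ changes by $O_k(c_1+\nu)$, which is less than $b/4$ for small $c_1$.
\end{proof}

\begin{lem}\label{capture}
If $\mu$ and $\nu$ are small depending on $k,b$, then the initial data of $(k,b)$-captured solutions that are not stopped have measure at most $C_{k,b}\min(\mu^\kappa,\Theta\sqrt\mu)$.
\end{lem}

\begin{proof}
Let $\mathcal Z=\{|k\cdot\omega|\le C_k\sqrt\mu\}$, with $C_k$ large. Let $u(\tau^0)\le-b$. We follow the solution from $\tau^0$ in a time direction in which at least half of $[0,1]$ remains.

\emph{First bound.} Suppose that $N_b=0$. While $u\le0$ the solution is in $\mathcal Z$, so the intervals it enters are again of type $k$. By (\ref{E}) and (\ref{eqs}), Lemma \ref{well} applies with $\cQ=1+\gamma$. Thus the solution spends slow time at least $c_1/(1+\gamma)$ in $\mathcal Z$. By Lemma \ref{measure}, the time spent in $\mathcal Z$ has integral $O_k(\sqrt\mu)$ over $\cX$. So such solutions have measure $O_{k,b}(\sqrt\mu(1+\gamma))$. Together with (\ref{gamma}) and Lemma \ref{bad}, this gives the bound $C_{k,b}\sqrt\mu$ for $n=2$, and the bound $C_{k,b}\mu^\kappa$ for all $n$.

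\emph{Second bound.} It remains to get the bound $C_{k,b}\sqrt\mu/\nu$. Here we allow double resonances, and work in the original variables with regularized divisors, as in \cite{N76}. A prime denotes the derivative in $s=\sqrt\mu\,t=\tau/(\nu\sqrt\mu)$. All sums are over $l\in\Z^n\setminus\Z k$. Put
\[
x_l=\frac{l\cdot\omega(I,\tau)}{\sqrt\mu},\qquad a_l=H_{1,l}\,\me^{il\cdot\ph},\qquad q=\sqrt\mu+\sum\frac{\me^{-\sigma|l|}}{1+x_l^2},
\]
\[
\xi=\sum\frac{x_l\,a_l}{1+x_l^2}\,l,\qquad \zeta=-i\sum\frac{a_l}{1+x_l^2}\,l .
\]
The vectors $\xi,\zeta$ are real, with $\xi=O(\sqrt q)$ and $\zeta=O(q)$. By (\ref{motion}), $x_l'=O(|l|)$ and $a_l'=ix_la_l+O(\sqrt\mu\,\me^{-2\sigma|l|})$. Therefore
\[
q'=O(1),\qquad \xi'=\sum ia_l\,l+O(q),\qquad \zeta'=\xi+O(q).
\]
For $\tilde I=I+\sqrt\mu\,\xi$ and $\tilde\theta=k\cdot\ph+k\cdot\partial_I^2H_0(I,\tau)\zeta$ it follows that
\[
\tilde I'=-\sqrt\mu\,\big(k\,\partial_\theta F_k(I,k\cdot\ph,\tau)+O(q)\big),\qquad
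\tilde\theta'=k\cdot\omega(\tilde I,\tau)/\sqrt\mu+O_k(q).
\]
Write $\tilde I=\tilde I_*+\sqrt\mu\,Pk$ with $\tilde I_*=I_*(\tilde I,\tau)$, and evaluate $g,\beta,F$ at $(\tilde I_*,\tau)$. For bounded $P$,
\[
\tilde I_*'=\sqrt\mu\,(\nu\beta k+O(q)),\qquad P'=-\partial_\theta F(\tilde\theta)-\nu\beta+O_k(q),\qquad \tilde\theta'=gP+O_k(q).
\]
So $\tilde u=\frac12gP^2+F(\tilde\theta)-F^*$ satisfies $\tilde u'+\nu\beta\tilde\theta'=O_k(q)$. Lemma \ref{well} applies to $\tilde I_*,\tilde\theta,\tilde u$ with $\cQ=q/(\nu\sqrt\mu)\ge1$.

At time $\tau^0$ we have $\tilde u=u+O_k(\sqrt q+\mu^{5\kappa})$. If $\tilde u(\tau^0)\le-b/2$, the solution stays in $\mathcal Z$ until $\int q\,\dif s=\int\cQ\,\dif\tau$ reaches $c_1$. Otherwise $q(\tau^0)\ge c_{k,b}$. Since $q'$ and $(k\cdot\omega)'/\sqrt\mu$ are bounded, the solution then stays in $\mathcal Z$, with $q\ge c_{k,b}/2$, on an $s$-interval of fixed length. In both cases
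\[
\int_0^1q\,\mathbf 1_{\mathcal Z}\,\dif\tau\ge c_{k,b}\,\nu\sqrt\mu .
\]
By Lemma \ref{measure}, the part of $\mathcal Z$ where $|x_l|\le2^j$ has measure $O_k(2^j\mu)$, uniformly in $l$ and $\tau$. So the left side has integral $O_k(\mu)$ over $\cX$. Chebyshev's inequality gives the required bound.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

\subsubsection{Principal identity}

Let $\cA=\cX$ if $n=2$ or $\eps\ge\mu^{3/2}$, and let $\cA=\{N_b=0\}$ otherwise. Then $\mes(\cX\setminus\cA)\le\mu^{2\kappa}$. For $x\in\cA$ the action varies by $O(\delta_1)$ on every interval.

A \emph{run} is a maximal block of consecutive intervals of the same type, $0$ or $k$. On each run choose a modified action $J$: it is $J_0$ for type $0$, and $J_k$ or $\tilde J_k$ for type $k$. With square brackets denoting increments up to time $\tau$,
\begin{equation}\label{identity}
I(\tau)-I(0)=\sum_{\text{runs}}[J]+\sum_{\text{runs}}[I-J]+\sum_{\text{bad intervals}}[I].
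\end{equation}

A common end of two runs is called a \emph{junction}. At a junction next to a run of type $k$, the quantity $|k\cdot\omega|$ has just crossed the level $\delta_3$. It varies by $O(L\delta_1)$ on an interval. Hence at such a junction
\begin{equation}\label{junction}
\delta_3/2\le|k\cdot\omega|\le2\delta_3,\qquad |z|\ge c\mu^{-3\kappa}/L,\qquad \sgn z=\sgn(k\cdot\omega).
\end{equation}
By Lemma \ref{measure}, the number of junctions has integral $O(L^n\delta_3/\delta_1)=O(L^n\mu^{-2\kappa})$. So errors of size $O(L\mu^{1/2+3\kappa})$ at each junction add up, after integration, to
\begin{equation}\label{jerr}
O(L^{n+1}\mu^{1/2+\kappa})=o(\sqrt\mu).
\end{equation}
At most $2+2N_b$ ends of runs are not junctions. At each of them $I-J=O(\sqrt\mu)$. By Lemma \ref{bad}, the bad intervals and the ends of runs adjacent to them contribute $O(\delta_1\mu^{2\kappa})=o(\sqrt\mu)$ after integration over $\cA$. Here and below $o(\cdot)$ refers to $\mu\to0$ and is uniform in $\eps$.

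\subsubsection{Estimate of the mean deviation}

Use $J_k$ on all resonant runs. By (\ref{J0}), (\ref{junction}) and Lemma \ref{crude}, the terms $I-J$ at junctions are covered by (\ref{jerr}). Moreover,
\begin{equation}\label{tail}
\sum_{K_0<|k|\le L}\sqrt{m_k}\le C\me^{-\sigma K_0/2}+o(1),\qquad K_0\ge0 .
\end{equation}
Lemmas \ref{far}, \ref{crude} and identity (\ref{identity}) now give
\begin{equation}\label{mean}
\int_\cA\ \max_{0\le\tau\le1}|I(\tau)-I(0)|\,\dif x\le C\sqrt\mu .
\end{equation}
In particular, the stopped solutions in $\cA$ have measure $O(\sqrt\mu)$.

\subsubsection{Estimate of the remainder}

Fix $K_0$ and $b$. Let $\cE$ consist of $\cX\setminus\cA$, the initial data of stopped solutions, and those of $(k,b)$-captured solutions with $|k|\le K_0$. Then (\ref{mesE}) follows from (\ref{mean}) and Lemma \ref{capture}. Here we use that $\Theta\sqrt\mu\ge1$ whenever $\cA\ne\cX$.

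For $x\notin\cE$ use (\ref{identity}) at $\tau=1$, with $\tilde J_k$ for $|k|\le K_0$ and $J_k$ for $|k|>K_0$. By (\ref{offset}) and (\ref{junction}),
\[
I(1)-I(0)=\sqrt\mu\sum_{|k|\le K_0}M_k+\mathcal R,\qquad M_k=\sum\pm\sgn(k\cdot\omega)\,W_k(I_*,\tau).
\]
The last sum is over the junctions next to runs of type $k$, with the sign $+$ at the right end of a run and $-$ at its left end. The remainder $\mathcal R$ consists of the increments $[J]$, the errors at junctions, the terms due to bad intervals, and the values of $I-J$ at $\tau=0,1$. These two values are $o(\sqrt\mu)$, unless the first or the last interval is resonant, which happens on a set of measure $O(L^n\delta_3)$. Lemmas \ref{far}, \ref{crude}, \ref{fine} and estimates (\ref{jerr}), (\ref{tail}) give
\begin{equation}\label{rem}
\frac1{\sqrt\mu}\int_{\cX\setminus\cE}|\mathcal R|\,\dif x\le C\me^{-\sigma K_0/2}+C_{K_0}\sqrt b+C_{K_0,b}\,\nu+o(1).
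\end{equation}

\subsubsection{Estimate of $M_k$}

We claim that
\begin{equation}\label{Mk}
\int_{\cX\setminus\cE}\Big|M_k-2\sum_{\tau_*}\sgn(k\cdot\partial_\tau\omega)\,W_k\Big|\,\dif x=o(1),
\end{equation}
where $\tau_*$ runs over the zeros of $k\cdot\omega(I(0),\cdot)$ and the summand is evaluated at $(I(0),\tau_*)$.

By (\ref{mean}) and Lemma \ref{bad}, outside a set of measure $o(1)$ we have $N_b=0$ and $\max|I(\tau)-I(0)|\le\mu^{\kappa/2}\delta_1$. Take such a solution with typical $I(0)$, and let $\mu$ be small depending only on $I(0)$ and $k$. The division points with $|k\cdot\omega|<\delta_3$ lie within $O(\delta_3)$ of the zeros $\tau_*$. Near each zero, the values of $k\cdot\omega$ at the division points form a strictly monotone sequence with steps of order $\delta_1$. So each zero corresponds to exactly one run of type $k$, and there are no other such runs. The two ends of this run contribute $2\sgn(k\cdot\partial_\tau\omega)W_k+o(1)$ to $M_k$. Thus the integrand in (\ref{Mk}) tends to zero in measure.

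To pass to the integral we show that $|M_k|\le C_{k,b}(1+N_b)$ on $\cX\setminus\cE$. Consider two successive runs of type $k$ with no bad interval between them. In the gap $k\cdot\omega$ keeps its sign. So the right end of the first run and the left end of the second contribute a difference of two values of $W_k$. If the gap has length $\Delta\tau$, then $\Delta\tau\ge\delta_1/2$, and the two values of $I_*$ differ by $O_k(\Delta\tau)$. Since $W_k$ is Lipschitz, all these differences add up to $O_{k,b}(1)$. At most $2+2N_b$ terms remain unpaired. This proves the bound, and (\ref{Mk}) follows because $\int N_b\,\dif x\to0$.

By (\ref{W}), (\ref{rem}), (\ref{Mk}) and the bound $|S_kk|\le C\me^{-\sigma|k|}$, the left side of (\ref{formula}) is at most
\[
\sqrt\mu\,\big(C\me^{-\sigma K_0/2}+C_{K_0}\sqrt b+C_{K_0,b}\,\nu+o(1)\big).
\]
Choose $K_0$, then $b$, then $\nu_0$ and $\mu_0$. Theorem \ref{thm1} is proved.\qed

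\subsection{Proofs of the statements on periodic systems}

\subsubsection{Proof of Corollary \ref{cor1} and Theorem \ref{thm2}}

The map $x\mapsto x_m=(I(m),\ph(m))$ is injective and preserves measure, and the equations are the same on every period. Summing (\ref{formula}) and (\ref{mesE}) over $m<N$ gives Corollary \ref{cor1}.

For Theorem \ref{thm2} we apply the preceding results with $B_1$ as the ball of initial actions, stopping the solutions on a larger ball. In cases (a) and (b) the set $\cA$ is the whole set of initial data. Summing (\ref{mean}) over $N$ periods and using Chebyshev's inequality, we get the last assertion of the theorem for $\varrho<\operatorname{dist}(B_0,\partial B_1)$.

To prove (\ref{destr}), let $d<\operatorname{dist}(B_0,\partial B_1)$ and $N=\lfloor T/\sqrt\mu\rfloor$. Let $X\subset\cX$ be the set on which (\ref{destr}) fails. For $x\in X$ all points $x_m$, $m\le N$, lie in $B_1\times\T^n$. Apply Theorem \ref{thm1} with a small $\eta_1$ in place of $\eta$. Choose a continuous field $\hat v$ on $\bar B_1$ with $\int_{B_1\times\T^n}|v-\hat v|\le\eta_1$, and let $\varpi$ be its modulus of continuity. Put
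\[
e_m=I(m+1)-I(m)-\sqrt\mu\,\hat v(I(m)).
\]
On $X$ we have
\[
\sqrt\mu\,N\,|\hat v(I(0))|\le T\varpi(d)+d+\sum_{m<N}|e_m| .
\]
The integral of $|e_m|$ over the part of $X$ where $x_m\notin\cE$ is at most $2\eta_1\sqrt\mu$. The remaining part has measure at most $C_{\eta_1}\Theta\sqrt\mu$. On it $|e_m|\le2d/\Theta+\sqrt\mu\max|\hat v|$, by the definition of $X$. Hence
\[
\sqrt\mu\,N\int_X|v(I(0))|\,\dif x\le3T\eta_1+C\big(T\varpi(d)+d\big)+C_{\eta_1}T\big(2d+\Theta\sqrt\mu\max|\hat v|\big).
\]
Choose $d$, and then $\mu$, so small that the right side is at most $4T\eta_1$ and $\sqrt\mu N\ge T/2$. Then $\int_X|v(I(0))|\,\dif x\le8\eta_1$.

Since $v\ne0$ almost everywhere, there is $v_0>0$ such that $|v(I(0))|\ge v_0$ outside a subset of $\cX$ of measure $\eta/2$. Taking $\eta_1=v_0\eta/16$, we obtain $\mes X\le\eta$.\qed

\subsubsection{Proof of Theorem \ref{thm3}}

For $\eta>0$ let $\mathcal U_\eta$ be the set of $H_1$ with $\mes\{I\in B:v(I)=0\}<\eta$. It is open by (\ref{cont}). By Baire's theorem it suffices to prove that it is dense.

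By analyticity, for almost every $I$ the direction of $\omega(I,\tau)$ is not constant in $\tau$. Then $k\cdot\omega(I,\cdot)$ changes sign for some $k$. So there are $K_0$, $j_0$ and a set $B'$ of typical points, with $\mes(B\setminus B')<\eta$, such that for each $I\in B'$ and some $|k|\le K_0$ the function $k\cdot\omega(I,\cdot)$ has between $1$ and $j_0$ zeros on a period.

First add $\varkappa\sum_{|k|\le K_0}\cos(k\cdot\ph)$ to $H_1$. At a given point of $\Sigma_k$, $|k|\le K_0$, the area $S_k$ vanishes for at most one $\varkappa$. By Fubini's theorem there are arbitrarily small $\varkappa$ for which these areas are positive at all crossings, for almost all $I\in B'$.

Next replace $F_k$ by $(1+c_k(\tau))^2F_k$ for $|k|\le K_0$, where the $c_k$ are small real trigonometric polynomials of degree $j_0$. This is a small change in our Banach space, because $F_k$ is the average of $H_1-H_{1,0}$ over a subtorus. It multiplies $S_k$ by $1+c_k(\tau)$ and does not affect the other areas. Hence $v(I)$ is an affine function of the coefficients of the $c_k$. For almost every $I\in B'$ this function is not constant, since a trigonometric polynomial of degree $j_0$ can take arbitrary values at $j_0$ points. By Fubini's theorem again, for almost all small coefficients $v\ne0$ almost everywhere in $B'$.\qed

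\section{Example}

Let $n=2$ and
\[
H_0=\tfrac12(I_1-\sin2\pi\tau)^2+I_2,\qquad H_1=-(2+\cos2\pi\tau)^2\cos\ph_1+\varkappa\,V(I_1,\ph_1,\ph_2,\tau).
\]
This is a particle in a wave whose amplitude and phase velocity are slowly modulated. The term $\varkappa V$ is an arbitrary analytic perturbation, periodic in $\tau$ and in the fast time $\ph_2$. The function $H_0$ is quasi-convex, and resonances occur whenever $I_1-\sin2\pi\tau$ is rational.

For $\varkappa=0$ only $k=(1,0)$ contributes to (\ref{v}), with $S_k=16(2+\cos2\pi\tau)$. If $|I_1|<1$, there are two crossings per period, at $\cos2\pi\tau_*=\pm\sqrt{1-I_1^2}$, with signs $\mp$. Therefore
\[
v(I)=\Big(-\frac{16}\pi\sqrt{1-I_1^2},\ 0\Big)\ \text{ for }|I_1|<1,\qquad v(I)=0\ \text{ for }|I_1|>1 .
\]
For small $\varkappa\ne0$ the other resonances act as well, and by (\ref{cont}) the field $v$ changes by $O(\sqrt{|\varkappa|})$ in $L^1$. By Theorem \ref{thm3}, an arbitrarily small analytic change of $H_1$ makes $v$ non-zero almost everywhere, including the region $|I_1|>1$. Theorem \ref{thm2} then shows that nearly all solutions change their actions by an amount independent of $\mu$ within $\mu^{-1/2}$ periods. Slowing the modulation down within the range (\ref{range}) does not increase this number of periods.

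\end{document}
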